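\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{problem}[lemma]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{assumption}[lemma]{Assumption}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
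\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SB}{SB}

\begin{document}

\title[Birational models of Hilbert schemes of del Pezzo surfaces]{Bridgeland stability and birational models of Hilbert schemes of points on del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The birational models of the Hilbert scheme of points on $\PP^2$ are moduli spaces of Bridgeland semistable objects, and Bertram and Coskun proposed a similar picture for other rational surfaces. We establish it for all del Pezzo surfaces and any number of points. To each movable divisor not pulled back from the symmetric product we attach an explicit stability condition. Its moduli space is the model of the divisor, and the ideal sheaves that it destabilizes form the stable base locus. It follows that every small $\Q$-factorial modification of the Hilbert scheme is smooth. The same results hold for moduli spaces of sheaves with coprime rank and degree and nonminimal second Chern class.
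\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

One expects the birational models of a moduli space to solve moduli problems of their own. For Hilbert schemes of points on a surface, the natural candidates come from Bridgeland stability. We confirm this expectation for every complex del Pezzo surface. We first fix the language needed to state the result.

Let $S$ be a del Pezzo surface with canonical class $K$, and let $S^{[n]}$ be its Hilbert scheme of $n\geq 2$ points. A class $L$ on $S$ induces a class $L[n]$ on $S^{[n]}$, pulled back from the symmetric product. By Fogarty \cite{Fogarty}, these classes and $\frac12 B$ generate the Picard group, where $B$ is the divisor of nonreduced schemes.

\begin{definition}
Let $D$ be an effective $\Q$-divisor on a Mori dream space $M$. The \emph{model} of $D$ is $\Proj\bigoplus_{k\geq0}H^0(M,\lfloor kD\rfloor)$. We write $\SB(D)$ for the stable base locus of $D$, and call $D$ \emph{movable} if $\SB(D)$ has codimension at least $2$.
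\end{definition}

The Hilbert scheme $S^{[n]}$ is a Mori dream space. Removing fixed components does not change a model, so every model is the model of a movable divisor.

\begin{problem}\label{problem}
Given a movable divisor $D$ on $S^{[n]}$, find a Bridgeland stability condition whose moduli space is the model of $D$ and which destabilizes exactly the ideal sheaves in $\SB(D)$.
\end{problem}

For $\PP^2$, this correspondence was conjectured in \cite{ABCH} and established by Bertram, Martinez and Wang \cite{BMW} and by Li and Zhao \cite{LZ1,LZ2}. Bertram and Coskun \cite{BC} proposed extending it to other rational surfaces and worked out examples. Li and Zhao \cite{LZ3} raise the problem for Poisson surfaces and identify two obstacles. New components might appear when a wall is crossed, and it is hard to decide when the moduli spaces are nonempty.

For $s\in\R$, let $\cA_s$ be the tilt of the category of coherent sheaves at the slope $s$ with respect to $-K$ (see \S\ref{ss-bridgeland}). For $L\in\Pic(S)_\Q$, consider the central charge
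$$\cZ_{L,s}(E)=-\ch_2(E)-\Big(L-\frac K2\Big)\cdot c_1(E)-n\rk(E)+i\big(-K\cdot c_1(E)-s\rk(E)\big).$$
These central charges solve Problem \ref{problem}.

\begin{theorem}\label{thm-hilb}
Let $D=L[n]-\frac12B$ be a movable $\Q$-divisor on $S^{[n]}$. If $s$ is smaller than, and sufficiently close to, $K\cdot(L-\frac K2)$, then $\sigma=(\cA_s,\cZ_{L,s})$ is a stability condition with the following properties.
\begin{enumerate}
\item The moduli space of $\sigma$-semistable objects of Chern character $(1,0,-n)$ is isomorphic to the model of $D$. In particular, it is nonempty, irreducible, normal and projective.
\item A scheme $Z$ lies in $\SB(D)$ if and only if $\cI_Z$ is not $\sigma$-semistable.
\item There are no strictly $\sigma$-semistable objects of Chern character $(1,0,-n)$ if and only if $D$ is ample on some small $\Q$-factorial modification of $S^{[n]}$.
\end{enumerate}
\end{theorem}

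Part (3) says that Bridgeland walls and Mori walls coincide in the movable cone. The theorem also controls the singularities of the models.

\begin{corollary}\label{cor-hilb}
The model of an effective divisor on $S^{[n]}$ is either a Bridgeland moduli space or the $n$th symmetric product of the model of a divisor on $S$. Every small $\Q$-factorial modification of $S^{[n]}$ is smooth and is a fine moduli space of Bridgeland stable objects.
\end{corollary}

Put $\beta=\frac K2-L$. If $\beta^2>2n$, then $\sigma$ may be replaced by the familiar \emph{divisorial} stability condition with central charge $-\int e^{-\beta-i\omega}\ch$, where $\omega$ is any ample class with $\omega^2=\beta^2-2n$ (Corollary \ref{cor-divisorial}). On surfaces of small degree, these stability conditions do not reach the whole movable cone.

\begin{example}
Let $S$ be a cubic surface. Sending a scheme of length $2$ to the residual point on the line it spans gives a rational map $S^{[2]}\dashrightarrow S$. Compose it with a conic bundle $|C|\colon S\to\PP^1$. The schemes containing a general point $x$ form the blowup of $S$ at $x$, and there the first map is given by the Geiser involution. Hence the resulting pencil has class $2(L[2]-\frac12B)$ with $L=-K-\frac12C$. For this movable class, $\beta^2=\frac{15}4<2n$.
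\end{example}

Our proof works equally well in higher rank. Let $H_0$ be the primitive class on the ray of $-K$, and measure slopes with respect to $-K$.

\begin{assumption}\label{assumption}
The Chern character $v$ is one of the following.
\begin{enumerate}
\item $v=(1,0,-n)$ with $n\geq2$.
\item $v$ has rank $r\geq2$ coprime to $c_1(v)\cdot H_0$, and there is a stable sheaf of rank $r$ with Chern classes $c_1(v)$ and $c_2(v)-1$.
\end{enumerate}
\end{assumption}

For given $r$ and $c_1$, the last condition excludes only the nonempty moduli space with the smallest $c_2$.

\begin{theorem}\label{thm-higher}
Let $v$ satisfy Assumption \ref{assumption}, and let $M$ be the moduli space of stable sheaves of class $v$. Every small $\Q$-factorial modification of $M$ is smooth, and is a fine moduli space of Bridgeland stable objects of class $v$ or of the dual class $v^\vee$.
\end{theorem}

The full analogue of Theorem \ref{thm-hilb} for $M$ is Theorem \ref{thm-main}. We do not treat classes outside Assumption \ref{assumption}, or rational surfaces on which $-K$ is not ample.

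Results of this kind are known for K3 \cite{BM3}, abelian \cite{Yoshioka} and Enriques surfaces \cite{NY}. On del Pezzo surfaces other than $\PP^2$, the earlier results are partial. The nef cones of the Hilbert schemes are computed in \cite{BC,Nef}. Liu \cite{Liu} gives the formula matching the two kinds of walls, assuming that a global Bayer--Macr\`i map exists. Koseki \cite{Koseki} treats the minimal model program associated with blowing down a curve, and Cavey, Gorsky, Oblomkov and Turner \cite{CGOT} find the models and base loci in the local case of the blown-up affine plane. Li and Zhao \cite{LZ3} prove that the stable locus is smooth for divisorial stability conditions with $\omega$ proportional to $-K$. Projectivity was proved in Picard rank $2$ by Arcara and Miles \cite{AM}, and in general in a recent preprint of Mizuno and Yoshida \cite{MY}, which we will not need.

The proof follows the ray $D-\tau K_M$ from $\tau\gg0$ down to $\tau=0$. It requires no classification of stable sheaves or of walls. In their place we use a single observation: no object with nonzero class can be cohomologically orthogonal to all the sheaves in $M$ outside codimension $2$, because its theta divisor would be trivial. We show that such an object would exist if a new component or a new divisor appeared at a wall. We also show that it would exist if the ray left a region cut out by inequalities of Dr\'ezet--Le Potier type. Inside that region, the covering radius of the lattice $E_8$ guarantees that the required stability conditions exist.

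Background on moduli spaces and stability conditions is gathered in \S\ref{sec-prelim}. We attach stability conditions to divisors in \S\ref{sec-corr}, and prove two vanishing theorems for them in \S\ref{sec-vanishing}. Section \ref{sec-walls} carries out the wall-crossing, and \S\ref{sec-models} identifies the models and the base loci.

\section{Preliminaries}\label{sec-prelim}

This section sets up notation and states the known results that we use. The book \cite{HL} is a general reference for sheaves, and \cite{HK} for Mori dream spaces.

\subsection{Numerical invariants}
Put $H=-K$ and $d=H^2$. We identify classes $w\in K(S)$ with their Chern characters and set $\deg w=H\cdot c_1(w)$. If $\rk w\neq0$, we define
$$\nu(w)=\frac{c_1(w)}{\rk w},\qquad \mu(w)=H\cdot\nu(w),\qquad \Delta(w)=\frac{\nu(w)^2}2-\frac{\ch_2(w)}{\rk w}.$$
A \emph{(semi)stable sheaf} always means a torsion-free $\mu$-(semi)stable sheaf. Split the Euler form into its symmetric and antisymmetric parts:
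$$\chi(w,w')=-Q(w,w')+\tfrac12\delta(w,w').$$
Writing $w=(k,c,e)$ and $w'=(k',c',e')$, Riemann--Roch gives
$$Q(w,w')=c\cdot c'-ke'-k'e-kk',\qquad \delta(w,w')=k\deg w'-k'\deg w.$$
Both $2Q(w,w')$ and $Q(w):=Q(w,w)$ are integers. If $kk'\neq0$, then
\begin{equation}\label{eq-Q}
Q(w,w')=kk'\Big(\Delta(w)+\Delta(w')-1-\tfrac12\big(\nu(w)-\nu(w')\big)^2\Big).
\end{equation}
Semistable sheaves have $\Delta\geq0$. A stable sheaf $A$ has $\Ext^2(A,A)=0$, so $Q(A)\geq-1$; that is,
\begin{equation}\label{eq-stable}
\Delta(A)\geq\frac12-\frac1{2\rk(A)^2}.
\end{equation}

From now on $v$ satisfies Assumption \ref{assumption}, and $r=\rk v$. The class $v+[\OO_x]$ contains a stable sheaf, so
\begin{equation}\label{eq-Qv}
Q(v)=Q(v+[\OO_x])+2r\geq2r-1.
\end{equation}
In particular, $\Delta(v)>\frac12$.

\subsection{Moduli spaces of sheaves}
Every semistable sheaf of class $v$ is stable. These sheaves form a stack $\cM$ with a fine moduli space $M$, which is smooth and projective of dimension $Q(v)+1$. If $r\geq2$, the sheaves $E$ for which $E^{\vee\vee}/E$ has length $l$ form a locus of codimension at least $l(r-1)$ (see \cite[Theorem 6.A.1]{HL}). The same holds for the class $v+[\OO_x]$.

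Every homomorphism $f\colon K(S)\to\Z$ has the form $\chi(\zeta\otimes-)$ for a unique $\zeta\in K(S)$. A family $\cE$ of complexes over a base $T$ then determines the line bundle
$$\lambda(f)=\det\big(Rp_{T*}(\cE\otimes p_S^*\zeta)\big)^{-1}.$$
We extend $\lambda$ linearly over $\Q$ and use the same symbol on every stack of complexes. Let $v^\perp$ be the space of homomorphisms $f\colon K(S)\to\Q$ with $f(v)=0$. For these, $\lambda(f)$ is a well-defined class on $M$. We call an open subset \emph{large} if its complement has codimension at least $2$.

\begin{proposition}\label{prop-M}\
\begin{enumerate}
\item $M$ is irreducible, and $\lambda\colon v^\perp\to\Pic(M)_\Q$ is an isomorphism.
\item The class $-K_M=\lambda(\delta(v,-))$ is semiample and big, and $M$ is a Mori dream space.
\item Let $U\subset M$ be a large open set and let $A\in D^b(S)$. If $\RHom(A,E)=0$ for all $E\in U$, or if $\RHom(E,A)=0$ for all $E\in U$, then $[A]=0$.
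\end{enumerate}
\end{proposition}

\begin{proof}
(1) For $r=1$ this is Fogarty's theorem, so let $r\geq2$. The diagonal of $M\times M$ is the Chern class of degree $\dim M$ of $-\RHom(\cE,\cE')$, where $\cE$ and $\cE'$ are any universal families on the two factors \cite{Beauville,Markman}. This identity is polynomial in the line bundles by which the families may be twisted, so it survives rational twists. Thus $H^*(M,\Q)$ is generated by the K\"unneth components of $\ch(\cE)$, normalized so that $c_1(\cE|_{M\times\{x\}})=0$. In degree $0$ this shows that $M$ is connected, and in degree $2$ that $\lambda$ is surjective.

Let $F$ be a stable vector bundle of class $v+[\OO_x]$. The kernels of the surjections $F\to\OO_x$, for $x\in S$, define a morphism $\PP(F)\to M$. It pulls $\lambda(f)$ back to $c_1(\zeta)+\rk(\zeta)\,c_1(\OO_{\PP(F)}(1))$. If this class vanishes, then $f$ is a multiple of the rank, and $f(v)=0$ forces $f=0$.

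(2) The formula for $K_M$ follows from Grothendieck--Riemann--Roch. A multiple of this class defines the Hilbert--Chow morphism if $r=1$, and the morphism to the Donaldson--Uhlenbeck space if $r\geq2$ \cite[\S\S8.2--8.3]{HL}. Both are birational onto their images. So $M$ is weak Fano, and \cite[Corollary 1.3.2]{BCHM} applies.

(3) Let $f$ be $\chi(A,-)$ in the first case and $\chi(-,A)=\chi(A(H),-)$ in the second. Then $f\in v^\perp$, and $\lambda(f)|_U$ is the determinant of an acyclic complex. Hence $\lambda(f)$ is trivial on $M$, and $f=0$ by (1).
\end{proof}

By \cite[Proposition 1.11]{HK}, the movable cone of $M$ is the union of the nef cones of finitely many small $\Q$-factorial modifications, and nef divisors on these are semiample.

\subsection{Bridgeland stability}\label{ss-bridgeland}
Let $\cA_s$ be the category of complexes $E$ with cohomology in degrees $-1$ and $0$ such that $\mathcal H^{-1}(E)$ is torsion-free with $\mu_{\max}\leq s$, and $\mathcal H^0(E)$ is torsion or has $\mu_{\min}>s$. Put
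$$g_s(w)=\deg w-s\rk w.$$
The construction of Bridgeland and Arcara--Bertram \cite{Bridgeland,AB} has the following extension.

\begin{theorem}[{Fu--Li--Zhao \cite{FLZ}, Dell \cite[\S5]{Dell}}]\label{thm-dell}
Let $f\colon K(S)\to\R$ be a homomorphism with $f(\OO_x)=1$. Suppose that, for some $\eps>0$,
\begin{equation}\label{eq-star}
f(A)\leq-\eps\rk A\quad\text{for all semistable sheaves $A$ with }|\mu(A)-s|\leq\eps.
\end{equation}
Then $\sigma=(\cA_s,-f+ig_s)$ is a stability condition with the support property. It depends continuously on $(f,s)$ and lies in the connected component containing the divisorial stability conditions.
\end{theorem}

We write $\cP_\sigma$ for the abelian category of $\sigma$-semistable objects of phase $\frac12$. For $\sigma$ as in the theorem, it consists of the $E\in\cA_s$ such that $f(E)=0$ and $f(F)\leq0$ for all subobjects $F\subset E$. Note that $f$ and $g_s$ never both vanish on a nonzero object of $\cA_s$.

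\begin{theorem}\label{thm-moduli}
Let $\sigma$ be as in Theorem \ref{thm-dell}, and let $w$ be a class with $f(w)=0$ and $g_s(w)>0$.
\begin{enumerate}
\item The objects of $\cP_\sigma$ of class $w$ form an open substack $\cM_\sigma(w)$, of finite type, in the stack of complexes without negative self-extensions. It has a proper good moduli space $M_\sigma(w)$, whose points are the S-equivalence classes.
\item If $f$ is rational, then $\lambda(f)$ descends to a $\Q$-line bundle $\ell_\sigma$ on $M_\sigma(w)$, and $\ell_\sigma$ has positive degree on every curve.
\end{enumerate}
\end{theorem}

For (1), see \cite{Lieblich,Toda,PT,AHH} and \cite[Theorem 21.24]{BLMNPS}. In (2), descent follows from \cite[Theorem 10.3]{Alper}, because $f$ vanishes on all stable factors. The positivity is the theorem of Bayer and Macr\`i \cite{BM2}, in the form \cite[Theorem 21.25]{BLMNPS}. When $w=v$, we write simply $\cM_\sigma$ and $M_\sigma$.

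We also need the usual local description of wall-crossing; see \cite[\S9]{Bridgeland} and \cite[Proposition 3.3]{BM1}.

\begin{lemma}\label{lem-local}
Let $\sigma_t$ be a continuous family of stability conditions whose central charges send $w$ to $i\R_{>0}$. For $t$ near $t_0$, the following hold for objects of class $w$ and phase $\frac12$.
\begin{enumerate}
\item A $\sigma_t$-semistable object is $\sigma_{t_0}$-semistable, and a $\sigma_{t_0}$-stable object is $\sigma_t$-stable.
\item The $\sigma_t$-stable factors of the $\sigma_{t_0}$-semistable objects lie in $\cP_{\sigma_{t_0}}$ and have finitely many classes.
\end{enumerate}
In particular, $\cP_{\sigma_t}$ is constant along a path on which the real part of the central charge is constant.
\end{lemma}

\section{Correspondence between divisors and stability conditions}\label{sec-corr}

We now produce stability conditions whose Bayer--Macr\`i class is a prescribed divisor. For $\beta\in N^1(S)_\R$, put $\ch^\beta=e^{-\beta}\ch$ and
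$$a(\beta)=\frac{(\nu(v)-\beta)^2}2-\Delta(v),\qquad b(\beta)=H\cdot\beta,\qquad f_\beta=\ch_2^\beta-a(\beta)\rk.$$
We drop $\beta$ from the notation when it is fixed. The $f_\beta$ are exactly the homomorphisms with $f(v)=0$ and $f(\OO_x)=1$. We will use the formulas
\begin{gather}
\frac{f_\beta(w)}{\rk w}=\frac{(\nu(w)-\beta)^2}2-\Delta(w)-a\leq\frac{(\mu(w)-b)^2}{2d}-\Delta(w)-a,\label{eq-f}\\
f_{\beta-\tau H}=f_\beta+\tau\big(\deg-\mu(v)\rk\big)=f_\beta+\frac\tau r\,\delta(v,-),\label{eq-ray}\\
f'_\beta(w):=f_\beta(w\otimes\OO(H))=f_\beta(w)+g_{b-d/2}(w).\label{eq-fprime}
\end{gather}
The inequality in \eqref{eq-f} is the Hodge index theorem. Set
$$\sigma_{\beta,s}=(\cA_s,-f_\beta+ig_s),$$
and set $D_\beta=\lambda(f_\beta)$ when $\beta$ is rational.

We have $f_\beta=\chi(\zeta\otimes-)$, where $\zeta$ has rank $1$, $\nu(\zeta)=\frac K2-\beta$ and $\Delta(\zeta)=a+1-\frac d8$. On $\PP^2$, this is the dictionary of Coskun and Huizenga between a wall and the class orthogonal to it \cite[Proposition 4.1]{CH}. For $v=(1,0,-n)$ and $\beta=\frac K2-L$, it gives $D_\beta=L[n]-\frac12B$, and the central charge of $\sigma_{\beta,s}$ is $\cZ_{L,s}$.

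\subsection{The Dr\'ezet--Le Potier condition}
The next definition is modeled on the inequalities of \cite{DLP} for the class of a stable bundle, applied here to $\zeta$.

\begin{definition}
The class $\beta$ \emph{satisfies} (DL) if $f_\beta(A)\leq0$ for every semistable sheaf $A$ with $|\mu(A)-b|\leq\frac d2$.
\end{definition}

By \eqref{eq-fprime}, it is equivalent to ask that $\min\{f_\beta(A),f'_\beta(A)\}\leq0$ whenever $A$ is semistable and $|\mu(A)-b+\frac d2|<d$. This range of slopes is open, so (DL) is a closed condition on $\beta$. By \eqref{eq-f}, it holds if $a\geq\frac d8$.

\begin{proposition}\label{prop-E8}
If $\beta$ satisfies \textup{(DL)}, then $a(\beta)>-\frac12$.
\end{proposition}

\begin{proof}
Let $R=H^\perp\subset\Pic(S)$, with the norm $|z|^2=-z^2$. Blowing up $d-1$ points of $S$ embeds $R$ primitively in $E_8$. The lattices $\Pic(S)$ and $E_8$ are unimodular, so both project orthogonally onto the dual lattice $R^*$. The covering radius of $E_8$ is $1$. Moreover, if $z_0$ is at distance exactly $1$ from $E_8$, its nearest lattice points are $z_0\pm u_1,\dots,z_0\pm u_8$ for an orthonormal basis $u_i$ \cite[Chapter 4, \S8.1]{CS}.

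Let $z_0$ be the projection of $\beta$ to $R_\R$. Choose a line bundle $N$ whose projection is a point of $R^*$ nearest to $z_0$. After twisting by a multiple of $H$, we have $N-\beta=tH+z$ with $|t|\leq\frac12$, $z\in R_\R$ and $|z|\leq1$. Applying (DL) to $N$ gives
$$2a\geq dt^2-|z|^2\geq-1.$$

Suppose that $a=-\frac12$. Then $t=0$, and $z_0$ is at distance $1$ from $R^*$. It is therefore at distance $1$ from $E_8$, and all of its nearest points in $E_8$ lie in $R_\R$. Hence $R=E_8$, $d=1$ and $\Pic(S)=\Z H\oplus R$. The classes $N_\pm=\beta\pm z$ are integral, and $\chi(\OO(N_--N_+-H))=-1$. So there is a nonsplit extension
$$0\to\OO(N_-)\to A\to\OO(N_++H)\to0.$$
The two line bundles have degrees $b$ and $b+1$. An invertible subsheaf of $A$ of degree at least $b+1$ would split the sequence, so $A$ is stable. It has $\nu(A)=\beta+\frac12H$ and $\Delta(A)=\frac38$. By \eqref{eq-f}, $f_\beta(A)/2=\frac18-\frac38+\frac12>0$, contrary to (DL).
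\end{proof}

\subsection{Admissible pairs}
To prove that (DL) persists along a ray, we must work slightly beyond the point where it might fail. We therefore introduce an open condition. Suppose that
\begin{equation}\label{eq-range}
s<\mu(v),\qquad |s-b|<\frac d2,\qquad (s-b)^2<d(2a+1).
\end{equation}
Put $\theta=\frac12+\frac{b-s}d\in(0,1)$ and $h=-f-\theta g_s$. Since $g_{b-d/2}=\theta g_s+(1-\theta)g_{s-d}$, we have
\begin{equation}\label{eq-h}
f=-h-\theta g_s,\qquad f'=-h+(1-\theta)g_{s-d}.
\end{equation}

\begin{definition}
The pair $(\beta,s)$ is \emph{admissible} if it satisfies \eqref{eq-range} and, for some $\eps>0$, we have $h(A)\geq\eps\rk A$ for every semistable sheaf $A$ with $s-d-\eps\leq\mu(A)\leq s+\eps$.
\end{definition}

\begin{lemma}\label{lem-open}
The admissible pairs form an open set, on which $\sigma_{\beta,s}$ is a continuous family of stability conditions.
\end{lemma}

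\begin{proof}
Let $(\beta,s)$ and $\mu(A)$ vary in bounded sets. The intersection form is negative definite on $H^\perp$ and $\Delta(A)\geq0$. So \eqref{eq-f} gives $h(A)\geq\rk A$ once $\nu(A)$ lies outside a fixed compact set. For $\nu(A)$ in that set, the functions $(\beta,s)\mapsto h(A)/\rk A$ are equicontinuous. This proves openness. By \eqref{eq-h}, admissibility implies \eqref{eq-star}, and Theorem \ref{thm-dell} applies.
\end{proof}

\begin{proposition}\label{prop-admissible}
Suppose that $\beta$ satisfies \textup{(DL)} and $b<\mu(v)$.
\begin{enumerate}
\item The pair $(\beta,s)$ is admissible for all $s\neq b$ sufficiently close to $b$. If $a>0$, it is also admissible for $s=b$.
\item Suppose that $\beta+\eta H$ satisfies \textup{(DL)} for all small $\eta>0$. Then $(\beta,s)$ is admissible for every $s$ satisfying \eqref{eq-range}, and $\cP_{\sigma_{\beta,s}}$ does not depend on $s$.
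\end{enumerate}
\end{proposition}

\begin{proof}
We first show that \eqref{eq-range} and \eqref{eq-star} imply admissibility. Shrink the $\eps$ in \eqref{eq-star} so that $|s-b|+\eps<\frac d2$. Let $A$ be semistable of slope $\mu$. If $b-\frac d2\leq\mu\leq s+\frac\eps2$, then (DL) and \eqref{eq-star} give
$$\frac{h(A)}{\rk A}=-\frac{f(A)}{\rk A}+\theta(s-\mu)\geq\min\Big\{\theta\eps,\frac\eps2\Big\}.$$
If $s-d-\frac\eps2\leq\mu\leq b-\frac d2$, they give
$$\frac{h(A)}{\rk A}=-\frac{f(A(H))}{\rk A}+(1-\theta)(\mu+d-s)\geq\min\Big\{(1-\theta)\eps,\frac\eps2\Big\}.$$

(1) By Proposition \ref{prop-E8}, condition \eqref{eq-range} holds for $s$ near $b$. By the same proposition, \eqref{eq-stable} and \eqref{eq-f}, there are $\eps>0$ and $r_0$ such that $f(A)\leq-\eps\rk A$ for all stable $A$ with $\rk A\geq r_0$ and $|\mu(A)-b|\leq\eps$. The slopes of sheaves of rank less than $r_0$ form a discrete set. Passing to Jordan--H\"older factors gives \eqref{eq-star} for all $s\neq b$ near $b$. If $a>0$, then \eqref{eq-star} holds at $s=b$ by \eqref{eq-f} alone.

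(2) Choose $\eta$ so small that $|s-b(\beta+\eta H)|<\frac d2$. For $A$ semistable of slope near $s$, equation \eqref{eq-ray} gives
$$\frac{f_\beta(A)}{\rk A}=\frac{f_{\beta+\eta H}(A)}{\rk A}+\eta\big(\mu(A)-\mu(v)\big)\leq-\eta\big(\mu(v)-\mu(A)\big).$$
Since $s<\mu(v)$, this proves \eqref{eq-star}. The solutions $s$ of \eqref{eq-range} form an interval, so the last claim follows from Lemma \ref{lem-local}.
\end{proof}

\section{Vanishing theorems}\label{sec-vanishing}

Throughout this section $(\beta,s)$ is admissible and $\sigma=\sigma_{\beta,s}$. We prove that the stacks $\cM_\sigma(w)$ are smooth, and that a failure of (DL) produces a sheaf orthogonal to all of $\cP_\sigma$.

Let $\cN$ be the category of torsion-free sheaves whose Harder--Narasimhan slopes lie in $(s-d,s]$. By admissibility, $h$ is positive on its nonzero objects. Let $\cT=\cA_s\cap\cA_{s-d}$. Then $(\cT,\cN)$ is a torsion pair in $\cA_{s-d}$, and $(\cN[1],\cT)$ is a torsion pair in $\cA_s$, the torsion class being listed first. If $E\in\cP_\sigma$, then $E(K)$ lies in $\cA_{s-d}$, and all of its subobjects there satisfy $f'\leq0$.

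\subsection{Smoothness}
For stable objects and $a>0$, the vanishing of $\Ext^2(E,E)$ is due to Li and Zhao, by an argument they credit to Bayer \cite{LZ3}. They treat all geometric stability conditions on $\PP^2$ in \cite{LZ2}. We need the following version, which allows $a\leq0$.

\begin{theorem}\label{thm-ext}
If $E,F\in\cP_\sigma$, then $\Ext^i(E,F)=0$ for $i\neq0,1$. Consequently, every nonempty $\cM_\sigma(w)$ is smooth of pure dimension $-\chi(w,w)$.
\end{theorem}

\begin{proof}
The case $i<0$ is clear. By Serre duality, $\Ext^i(E,F)^*=\Hom(F,E(K)[2-i])$. This vanishes for $i>2$, since $F$ is an extension of objects of $\cA_{s-d}$ and $\cA_{s-d}[1]$.

Suppose there is a nonzero map $F\to E(K)$. By the two torsion pairs, it factors through a map $F_1\to E_1$ between objects of $\cT$. Here $F_1$ is a quotient of $F$ in $\cA_s$, and $E_1$ is a subobject of $E(K)$ in $\cA_{s-d}$.

Let $I\neq0$ be the image of $F_1\to E_1$ in $\cA_s$. It is a quotient of $F$, so $f(I)\geq0$. It is a subobject of $E_1$, so it lies in $\cT$. Now let $N$ and $I'$ be the kernel and image of $I\to E_1$ in $\cA_{s-d}$. The cone of this map lies in $\cA_s$, so $N\in\cN$. By \eqref{eq-h},
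$$f'(I')=\big(f(I)+\theta g_s(I)\big)+h(N)+(1-\theta)g_{s-d}(I').$$
The first term is positive and the other two are nonnegative. But $I'$ is a subobject of $E(K)$, so $f'(I')\leq0$, a contradiction.

The last assertion follows from the deformation theory of complexes \cite{Lieblich}.
\end{proof}

\subsection{Orthogonal sheaves}
On $\PP^2$, exceptional bundles play the role of the sheaf $A$ below \cite{LZ2}. We find $A$ by a minimization instead.

\begin{theorem}\label{thm-orth}
Suppose that $\beta$ and $s$ are rational and that $\beta$ does not satisfy \textup{(DL)}. Then there is a sheaf $A$ of positive rank with $\RHom(E,A)=0$ for all $E\in\cP_\sigma$.
\end{theorem}

\begin{proof}
Let $\cS$ be the collection of semistable sheaves in $\cN$ on which both $f$ and $f'$ are positive. Let $A_0$ violate (DL). By \eqref{eq-fprime}, $A_0\in\cS$ if $\mu(A_0)\leq s$, and $A_0(K)\in\cS$ otherwise. So $\cS$ is nonempty. Since $h$ is rational and positive on $\cS$, we can choose $A\in\cS$ with $h(A)$ minimal.

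Put $x=-\theta g_s$ and $y=(1-\theta)g_{s-d}$, so that
$$f=x-h,\qquad f'=y-h.$$
The numbers $\kappa=h(A)/x(A)$ and $\kappa'=h(A)/y(A)$ lie in $(0,1)$. For sheaves of slope in $(s-d,s)$, the ratio $y/x$ is an increasing function of the slope. Fix $E\in\cP_\sigma$.

\emph{Step 1: $\Hom(E,A[1])=0$.} Otherwise, let $G\neq0$ be the image in $\cA_s$ of a nonzero map. Then $f(G)\geq0$ and $x(G)\leq0$, and these are not both zero, so $h(G)<0$. The quotient $A[1]/G$ has the form $A_1[1]$, where the torsion-free sheaf $A_1$ has $\mu_{\max}\leq s$ and fits into an exact sequence
$$A\to A_1\to\mathcal H^0(G)\to0.$$
Since $[A_1]=[A]+[G]$, we have
$$f(A_1)\geq f(A)>0,\qquad x(A_1)\leq x(A),\qquad h(A_1)<h(A).$$
In particular $A_1\neq0$. The sequence shows that $\mu_{\min}(A_1)\geq\mu(A)$, so $A_1\in\cN$.

The function $h-\kappa x=(1-\kappa)x-f$ vanishes on $A$, so it is nonpositive on $A_1$. It is then nonpositive on some Harder--Narasimhan factor $A'$ of $A_1$. Thus $0<h(A')\leq\kappa x(A')$, which gives $f(A')>0$. Since $\mu(A')\geq\mu(A)$,
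$$y(A')\geq\frac{y(A)}{x(A)}\,x(A')>\kappa x(A')\geq h(A').$$
Therefore $A'\in\cS$. But $h(A')\leq h(A_1)<h(A)$, contradicting the choice of $A$.

\emph{Step 2: $\Hom(A,E(K))=0$.} Otherwise, let $G\neq0$ and $A_2$ be the image and kernel in $\cA_{s-d}$ of a nonzero map. Then $f'(G)\leq0$ and $y(G)\geq0$, and these are not both zero, so $h(G)>0$. Since $[A_2]=[A]-[G]$, we have
$$f'(A_2)\geq f'(A)>0,\qquad y(A_2)\leq y(A),\qquad h(A_2)<h(A).$$
The object $A_2$ is a nonzero sheaf, and the exact sequence $0\to\mathcal H^{-1}(G)\to A_2\to A$ shows that it is torsion-free with $\mu_{\max}(A_2)\leq\mu(A)$. So $A_2\in\cN$.

The function $h-\kappa'y=(1-\kappa')y-f'$ is nonpositive on $A_2$, hence on some Harder--Narasimhan factor $A'$. This gives $f'(A')>0$. Since $\mu(A')\leq\mu(A)$,
$$x(A')\geq\frac{x(A)}{y(A)}\,y(A')>\kappa'y(A')\geq h(A').$$
Again $A'\in\cS$ and $h(A')<h(A)$, a contradiction.

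The two steps show that $\Ext^1(E,A)=\Ext^2(E,A)=0$. The groups $\Ext^i(E,A)$ with $i\leq0$ vanish because $E$ and $A[1]$ lie in $\cA_s$. Those with $i\geq3$ vanish by Serre duality, because $A$ and $E(K)$ lie in $\cA_{s-d}$.
\end{proof}

\section{Wall-crossing in the movable cone}\label{sec-walls}

The aim of this section is to show that the moduli stack changes only in codimension $2$ as long as the divisor stays movable. Both $\cM$ and $\cM_\sigma$ are open in the stack of complexes, so we may intersect them.

\begin{definition}
An admissible pair $(\beta,s)$, with $\sigma=\sigma_{\beta,s}$, is \emph{good} if $\cM\cap\cM_\sigma$ is large in both $\cM$ and $\cM_\sigma$.
\end{definition}

For a good pair, $\cM_\sigma$ is smooth and irreducible. By Hartogs' theorem,
\begin{equation}\label{eq-sections}
H^0(\cM_\sigma,\lambda(f))=H^0(M,\lambda(f))\qquad\text{for all integral }f\in v^\perp.
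\end{equation}

\begin{theorem}\label{thm-good}
Let $\beta$ be rational, and suppose that $D_\beta$ is movable. Then $\beta$ satisfies \textup{(DL)}, $b(\beta)<\mu(v)$, and every admissible pair $(\beta,s)$ is good.
\end{theorem}

We first study a single wall. Coprimality enters through the following lemma.

\begin{lemma}\label{lem-coprime}
Let $(\beta,s)$ be admissible.
\begin{enumerate}
\item If $w$ is the class of a stable factor of a strictly $\sigma_{\beta,s}$-semistable object of class $v$, then $\delta(v,w)\neq0$.
\item For small $\eps\neq0$, there are no strictly $\sigma_{\beta-\eps H,s}$-semistable objects of class $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\delta(v,w)=0$, then $(\rk w,c_1(w)\cdot H_0)$ is an integer multiple of the primitive vector $(r,c_1(v)\cdot H_0)$. This is incompatible with $0<g_s(w)<g_s(v)$, which proves (1). For (2), Lemma \ref{lem-local} shows that a stable factor would satisfy $f_\beta(w)=f_{\beta-\eps H}(w)=0$. Then $\delta(v,w)=0$ by \eqref{eq-ray}, contrary to (1).
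\end{proof}

\subsection{Reaching a wall}
The next result rules out new components and new divisors. Its proof combines a dimension count in the style of \cite{DLP} with a hyperbolic lattice attached to the wall, as in \cite{BM3}. The direction $\delta(v,-)$ is the analogue of Schofield's canonical stability for quivers \cite{Schofield}.

\begin{proposition}\label{prop-reach}
Let $(\beta,s)$ be admissible. If $(\beta-\eps H,s)$ is good for all small $\eps>0$, then $(\beta,s)$ is good.
\end{proposition}

We need two numerical lemmas.

\begin{lemma}\label{lem-hodge}
Let $(\beta,s)$ be admissible. Suppose that $w_1,w_2\in\ker f_\beta$ are linearly independent, with $g_s(w_i)>0$ and $Q(w_i)\geq0$. Then $Q(w_1,w_2)>\sqrt{Q(w_1)Q(w_2)}$.
\end{lemma}

\begin{proof}
On $\ker f_\beta$ we have $Q(w)=\ch_1^\beta(w)^2-(2a+1)(\rk w)^2$. If also $g_s(w)=0$, then $H\cdot\ch_1^\beta(w)=(s-b)\rk w$. By the Hodge index theorem and \eqref{eq-range}, $Q$ is negative definite on $\ker f_\beta\cap\ker g_s$. Rescale the $w_i$ so that $g_s(w_i)=1$. Then $Q(w_1-w_2)<0$, so $2Q(w_1,w_2)>Q(w_1)+Q(w_2)\geq2\sqrt{Q(w_1)Q(w_2)}$.
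\end{proof}

\begin{lemma}\label{lem-isotropic}
There is no $w\in K(S)$ with $Q(w)=0$, $Q(v,w)=\frac12$ and $\delta(v,w)=\pm1$.
\end{lemma}

\begin{proof}
Let $k=\rk w$. If $k=0$, then $c_1(w)^2=0$ and $K\cdot c_1(w)=\pm1$, which is impossible by parity. If $k=\pm1$, then $Q(w)$ is odd. Hence $|k|\geq2$ and $\Delta(w)=\frac12$. The class $z=\nu(v)-\nu(w)$ has $H\cdot z=\pm\frac1{rk}$, so $z^2\leq\frac1{r^2k^2}$. Equation \eqref{eq-Q} reads $rk(2\Delta(v)-1-z^2)=1$. Therefore
$$Q(v)=r^2(2\Delta(v)-1)=\frac rk+r^2z^2\leq\frac r2+\frac14<2r-1,$$
contradicting \eqref{eq-Qv}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-reach}]
Put $\sigma=\sigma_{\beta,s}$ and $\sigma_+=\sigma_{\beta-\eps H,s}$ with $\eps>0$ small. It suffices to show that $\cM_{\sigma_+}$ is large in $\cM_\sigma$.

Let $E\in\cM_\sigma\setminus\cM_{\sigma_+}$. Cut its $\sigma_+$-Harder--Narasimhan filtration at phase $\frac12$. By Lemma \ref{lem-local}, we get an exact sequence
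$$0\to A\to E\to G\to0$$
of nonzero objects of $\cP_\sigma$, in which $A$ has $\sigma_+$-phases greater than $\frac12$ and $G$ has $\sigma_+$-phases at most $\frac12$. Only finitely many classes $[A]$ occur. Since $f_{\beta-\eps H}(A)>0$, equation \eqref{eq-ray} gives $\delta(G,A)=\delta(v,A)\geq1$.

By Theorem \ref{thm-ext}, the pairs $(A,G)$ with given classes form a stack of dimension $-\chi(A,A)-\chi(G,G)$. The stack of extensions over it has fibers $[\Ext^1(G,A)/\Hom(G,A)]$, of dimension $-\chi(G,A)$, and it maps representably to $\cM_\sigma$. Its image therefore has codimension at least $-\chi(A,G)$. Suppose, for a contradiction, that $\chi(A,G)\geq-1$.

For every $F\in\cM_{\sigma_+}$ we have $\Hom(A,F)=0$. We also have $\Hom(F,G)=0$, because $F$ is $\sigma_+$-stable by Lemma \ref{lem-coprime} and $g_s(G)<g_s(F)$. By Theorem \ref{thm-ext},
$$\chi(A,v)=-\dim\Ext^1(A,F),\qquad\chi(v,G)=-\dim\Ext^1(F,G).$$
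If either number were zero, then $A$ or $G$ would be orthogonal to every $F\in\cM_{\sigma_+}$. Since $(\beta-\eps H,s)$ is good, Proposition \ref{prop-M}(3) forbids this. So both numbers are at most $-1$, and
$$Q(A)=\chi(A,G)-\chi(A,v)\geq0,\qquad Q(G)=\chi(A,G)-\chi(v,G)\geq0.$$
The classes of $A$ and $G$ are independent, since $\delta(G,A)\neq0$. Lemma \ref{lem-hodge} now gives
$$2\sqrt{Q(A)Q(G)}<2Q(A,G)=-2\chi(A,G)-\delta(G,A)\leq1.$$
This forces $Q(A,G)=\frac12$, $\delta(G,A)=1$ and $Q(A)Q(G)=0$. Then $[A]$ or $[G]$ contradicts Lemma \ref{lem-isotropic}.
\end{proof}

\subsection{Leaving a wall}
Movability prevents the loss of a divisor on the far side of a wall. This rests on the following lemma.

\begin{lemma}\label{lem-leave}
Let $(\beta,s)$ be admissible with $\beta$ rational, and put $\sigma=\sigma_{\beta,s}$. Let $f_\pm=f_{\beta\mp\eps H}$ for a rational $\eps>0$. If $E\in\cM_\sigma$ lies outside the stable base loci of both $\lambda(f_+)$ and $\lambda(f_-)$ on $\cM_\sigma$, then $E$ is $\sigma$-stable.
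\end{lemma}

\begin{proof}
For $k$ sufficiently divisible, choose sections $t_\pm$ of $\lambda(kf_\pm)$ that do not vanish at $E$. Their product is a section of $\lambda(2kf_\beta)$, so it is pulled back from $M_\sigma$. Hence it does not vanish at the direct sum $\bigoplus E_j$ of the stable factors of $E$, and neither does $t_+$. The automorphisms of $\bigoplus E_j$ must then act trivially on the fiber of $\lambda(kf_+)$. Scaling $E_j$ acts with weight $-kf_+(E_j)=-\frac{k\eps}r\delta(v,E_j)$. So $\delta(v,E_j)=0$, and $E$ is stable by Lemma \ref{lem-coprime}(1).
\end{proof}

\subsection{Proof of Theorem \ref{thm-good}}
Put $\beta_\tau=\beta-\tau H$. By \eqref{eq-ray} and Proposition \ref{prop-M}(2), the divisor $D_{\beta_\tau}=D_\beta-\frac\tau rK_M$ is movable for all rational $\tau\geq0$. Consider the statement
\begin{quote}
$P(\tau)$: the class $\beta_\tau$ satisfies (DL), $b(\beta_\tau)<\mu(v)$, and every admissible pair $(\beta_\tau,s)$ is good.
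\end{quote}

\emph{Step 1: $P(\tau)$ holds for $\tau\gg0$.} As $\tau\to\infty$, we have $a(\beta_\tau)\to\infty$ and $b(\beta_\tau)\to-\infty$. This gives the first two assertions. By Proposition \ref{prop-admissible}(2), it is enough to check the third for $s=b(\beta_\tau)$.

Up to rescaling the imaginary part, $\sigma_{\beta_\tau,s}$ is then the divisorial stability condition for $\beta_\tau$ and $\omega=tH$, where $dt^2=2a(\beta_\tau)$. In the half-plane of such conditions, the walls for $v$ to the left of the vertical wall are nested semicircles of bounded radius. Above them, the semistable objects are the twisted Gieseker semistable sheaves (see \cite{Maciocia} and \cite[\S2]{Nef}). For our $v$ these are the stable sheaves, so the moduli stack is $\cM$.

Let $\tau_0\geq0$ be minimal such that $P(\tau)$ holds for all $\tau>\tau_0$.

\emph{Step 2: $P(\tau_0)$ holds.} Condition (DL) is closed, so it holds at $\tau_0$. By Proposition \ref{prop-E8}, $a(\beta_{\tau_0})>-\frac12$. If $b(\beta_{\tau_0})$ were equal to $\mu(v)$, the Hodge index theorem would give $a(\beta_{\tau_0})\leq-\Delta(v)<-\frac12$. So $b(\beta_{\tau_0})<\mu(v)$. If $(\beta_{\tau_0},s)$ is admissible, then so is $(\beta_\tau,s)$ for $\tau$ near $\tau_0$. These pairs are good for $\tau>\tau_0$, and Proposition \ref{prop-reach} applies.

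\emph{Step 3: $\tau_0=0$.} Suppose that $\tau_0>0$. By Proposition \ref{prop-admissible}(1), there is a rational $s$ such that $(\beta_{\tau_0},s)$ is admissible. Let $\sigma$ be the corresponding stability condition.

We claim that the stable locus is large in $\cM_\sigma$. If there is a strictly semistable object, then $\tau_0$ is rational by Lemma \ref{lem-coprime}(1) and \eqref{eq-ray}. For rational $0<\eps<\tau_0$, the two divisors $D_{\beta_{\tau_0\pm\eps}}$ are movable. Since $(\beta_{\tau_0},s)$ is good, their stable base loci on $\cM_\sigma$ have codimension at least $2$ by \eqref{eq-sections}. Lemma \ref{lem-leave} proves the claim.

By Lemmas \ref{lem-open} and \ref{lem-local}(1), the pair $(\beta_\tau,s)$ is therefore good for all $\tau$ in an interval $J=(\tau_0-\eps,\tau_0)$. Let $\tau\in J$ be rational. If $\beta_\tau$ failed (DL), then Theorem \ref{thm-orth} would give a sheaf of positive rank orthogonal to a large open subset of $M$. This contradicts Proposition \ref{prop-M}(3). So (DL) holds at the rational points of $J$, and hence on all of $J$.

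By Proposition \ref{prop-admissible}(2), for $\tau\in J$ all admissible pairs $(\beta_\tau,s')$ have the same moduli stack, so all of them are good. Thus $P(\tau)$ holds on $J$, contradicting the minimality of $\tau_0$. We conclude that $P(0)$ holds. \qed

\section{Birational models and stable base loci}\label{sec-models}

We can now prove the main theorem. By Theorem \ref{thm-good} and Proposition \ref{prop-admissible}(1), it applies to every $s\neq b(\beta)$ sufficiently close to $b(\beta)$. Theorem \ref{thm-hilb} is the case $v=(1,0,-n)$.

\begin{theorem}\label{thm-main}
Let $v$ satisfy Assumption \ref{assumption}. Let $\beta$ be a rational class such that $D=D_\beta$ is movable, let $(\beta,s)$ be admissible, and put $\sigma=\sigma_{\beta,s}$.
\begin{enumerate}
\item The class $\ell_\sigma$ is ample, and $M_\sigma$ is the model of $D$.
\item A sheaf $E\in M$ lies in $\SB(D)$ if and only if it is not $\sigma$-semistable.
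\item Every object of $\cM_\sigma$ is stable if and only if $D$ is ample on some small $\Q$-factorial modification of $M$. In that case $M_\sigma$ is this modification, and it is a smooth fine moduli space.
\end{enumerate}
\end{theorem}

\begin{proof}
The pair $(\beta,s)$ is good by Theorem \ref{thm-good}. By \eqref{eq-sections}, for sufficiently divisible $k$,
\begin{equation}\label{eq-rings}
H^0(M_\sigma,k\ell_\sigma)=H^0(M,kD).
\end{equation}

(1) Choose a small $\Q$-factorial modification $M'$ of $M$ on which the transform $D'$ of $D$ is semiample. The classifying map $M'\dashrightarrow M_\sigma$ is dominant. It is defined on a large open set, where it pulls $\ell_\sigma$ back to $D'$. By Chow's lemma, we can resolve it by a smooth projective variety $W$, with $p\colon W\to M'$ birational and $q\colon W\to M_\sigma$ surjective. Then
$$p^*D'=q^*\ell_\sigma+F$$
for a $p$-exceptional $\Q$-divisor $F$. Since $q^*\ell_\sigma$ is nef, $F$ is effective by the negativity lemma \cite[Lemma 3.39]{KM}.

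By \eqref{eq-rings}, every section of $kp^*D'$ comes from $M_\sigma$, and so vanishes on $kF$. As $D'$ is semiample, $F=0$, and a multiple of $\ell_\sigma$ is globally generated. The morphism it defines contracts no curve by Theorem \ref{thm-moduli}(2), so it is finite. Hence $\ell_\sigma$ is ample, and \eqref{eq-rings} identifies $M_\sigma$ with the model of $D$.

(3) Suppose that every object of $\cM_\sigma$ is stable. Then $\cM_\sigma\to M_\sigma$ is a $\mathbb G_m$-gerbe, so $M_\sigma$ is smooth. Since $v$ is primitive, there is an integral $f$ with $f(v)=-1$, and the weight one line bundle $\lambda(f)$ trivializes the gerbe. Thus $M_\sigma$ is a fine moduli space. It is isomorphic to $M$ in codimension $1$, and $D$ is ample on it by (1).

Conversely, suppose that $D$ is ample on a small $\Q$-factorial modification $M'$. Then $M_\sigma=M'$ by (1). For small rational $\eps$, the transforms of $D_{\beta\pm\eps H}$ are ample on $M'$. Their pullbacks to $\cM_\sigma$ agree with $\lambda(f_{\beta\pm\eps H})$ on a large open set, hence everywhere. So these classes have empty stable base locus on $\cM_\sigma$, and Lemma \ref{lem-leave} shows that every object is stable.

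(2) If $E$ is $\sigma$-semistable, then some section of $k\ell_\sigma$ does not vanish at its image in $M_\sigma$. By \eqref{eq-rings}, $E\notin\SB(D)$.

For the converse, let $V=M\setminus\SB(D)$. For a small rational $\eps>0$, put $\sigma_+=\sigma_{\beta-\eps H,s}$ and $D_+=D-\frac\eps rK_M$. Since $-K_M$ is semiample, $\SB(D_+)\subset\SB(D)$. By (1), the classifying map therefore extends to a morphism $V\to M_{\sigma_+}$. By Lemma \ref{lem-coprime}(2) and part (3), the space $M_{\sigma_+}$ carries a universal family. Let $\cE'$ be its pullback to $V$.

After twisting by a line bundle on $V$, the family $\cE'$ is isomorphic to the universal sheaf $\cE$ over a large open subset of $V$. The stack of complexes has affine diagonal \cite[Tag 0DPW]{Stacks}, so $\mathrm{Isom}(\cE,\cE')$ is affine over $V$. As $V$ is smooth, the isomorphism extends over $V$. Thus every $E\in V$ is $\sigma_+$-stable, and so $\sigma$-semistable by Lemma \ref{lem-local}(1).
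\end{proof}

\begin{corollary}\label{cor-divisorial}
Let $\beta$ be rational, with $D_\beta$ movable and $a(\beta)>0$. Let $\omega$ be any real ample class with $\omega^2=2a(\beta)$. Then the conclusions of Theorem \ref{thm-main} hold for the divisorial stability condition with central charge $-\int e^{-\beta-i\omega}\ch$.
\end{corollary}

\begin{proof}
The pair $(\beta,b)$ is admissible by Theorem \ref{thm-good} and Proposition \ref{prop-admissible}(1). This is the case where $\omega$ is a multiple of $H$. The possible classes $\omega$ form a path-connected set, on which the real part of the central charge is always $-f_\beta$. Now apply Lemma \ref{lem-local}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-higher} and Corollary \ref{cor-hilb}]
Let $M'$ be a small $\Q$-factorial modification of $M$. By Proposition \ref{prop-M}(1), there is an $f\in v^\perp$ with $f(\OO_x)=\pm1$ such that $\lambda(f)$ is ample on $M'$. If $f(\OO_x)=1$, then $f=f_\beta$ for a rational $\beta$, and Theorem \ref{thm-main}(3) applies.

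If $r\leq2$, then $f(\OO_x)\geq0$ for every movable $\lambda(f)$. Indeed, $f(\OO_x)$ is the degree of $\lambda(f)$ on a family of curves that sweeps out a divisor. For $r=1$ these are the general fibers of the Hilbert--Chow morphism on $B$. For $r=2$ they are the fibers of the bundles $\PP(F)\to S$ in the proof of Proposition \ref{prop-M}.

If $r\geq3$, then the locally free sheaves form a large open subset of $M$. So $E\mapsto E^\vee$ identifies $M$ in codimension $1$ with the moduli space for $v^\vee$, and $v^\vee$ also satisfies Assumption \ref{assumption}. By Serre duality, this identification replaces the class $\zeta$ defining $\lambda(f)$ by $-\zeta^\vee\otimes\OO(K)$. It therefore reverses the sign of $f(\OO_x)=\rk\zeta$, and Theorem \ref{thm-main} applies to $v^\vee$ when $f(\OO_x)=-1$.

Finally, an effective divisor on $S^{[n]}$ has the same model as its movable part. By the above, this part is either a positive multiple of some $D_\beta$ or a class $L[n]$. The first case is Theorem \ref{thm-main}(1). In the second, $H^0(S^{[n]},kL[n])=\Sym^nH^0(S,kL)$, so the model is the $n$th symmetric product of the model of $L$.
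\end{proof}

We end by showing that the movability hypothesis cannot be dropped.

\begin{example}
Let $\Gamma\subset S$ be a $(-1)$-curve, and let $L_0$ be the pullback of an ample class under its contraction. Put $L=mL_0+2\Gamma$ with $m\gg0$, and $\beta=\frac K2-L$. Then $a(\beta)>0$. A general $Z\in S^{[n]}$ imposes independent conditions on $H^0(S,L)$, so it is not in the base locus of $L[n]-\frac12B$. However, $f_\beta(\OO_\Gamma)=L\cdot\Gamma+1=-1$, so the sequence
$$0\to\cI_Z(-\Gamma)\to\cI_Z\to\OO_\Gamma\to0$$
destabilizes $\cI_Z$ for $\sigma_{\beta,b}$. Thus the fixed components of a divisor must be removed before a stability condition is attached to it.
\end{example}

\end{document}
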